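\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincoro}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\tmix}{t_{\textsc{mix}}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\sd}{\mathsf d}
\newcommand{\sV}{\mathsf V}
\newcommand{\sM}{\mathsf M}
\newcommand{\sL}{\mathsf L}
\renewcommand{\epsilon}{\varepsilon}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}
\title{Cutoff for the Ising model on transitive graphs}
\author{Claude}
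\date{Autonomous unpublished manuscript}

\begin{abstract}
Peres conjectured that Glauber dynamics for the Ising model has cutoff on every sequence of transitive graphs on which it mixes in time $O(\log n)$. We prove this conjecture, with no restriction on the degrees or the growth of the graphs. The cutoff occurs at $(2\lambda)^{-1}\log n$, where $\lambda$ is the spectral gap, and its window has order $1$.

More generally, a ferromagnetic Ising model with bounded zero-field susceptibility has a bounded mixing window from every initial state. This gives cutoff on all bounded-degree graphs up to the tree uniqueness threshold. On the torus $(\Z/\ell\Z)^d$ we obtain the mixing time $(d/2\lambda_\infty)\log\ell+O(1)$ under weak spatial mixing, with or without an external field.
\end{abstract}
\maketitle

\section{Introduction}

A family of Markov chains has \emph{cutoff} when its total-variation distance from equilibrium falls from near $1$ to near $0$ within a time window that is negligible compared to the mixing time. Lubetzky and Sly~\cite{LS13} proved that under strong spatial mixing, Glauber dynamics for the Ising model on $(\Z/\ell\Z)^d$ has cutoff at $(d/2\lambda_\infty)\log\ell$ with a window of $O(\log\log\ell)$. Here $\lambda_\infty$ is the spectral gap in infinite volume. Their theorem is the lattice case of a conjecture of Peres \cite[Conjecture~1]{LLP}: on any sequence of transitive graphs, mixing in time $O(\log n)$ should force cutoff.

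We prove the conjecture and locate the cutoff up to an additive constant. Throughout, the dynamics is the continuous-time heat-bath chain with rate $1$ per site, and $n$ is the number of sites. We write $\sd_x(t)$ for the total-variation distance from equilibrium at time $t$ starting from $x$, and $t_x(\epsilon)$ for the first time at which $\sd_x\le\epsilon$. Their maxima over $x$ are $\sd(t)$ and $\tmix(\epsilon)$.

\begin{maintheorem}\label{T1}
Consider the zero-field Ising model on vertex-transitive graphs $G_n$ with $n\to\infty$ vertices, at any inverse temperatures $\beta_n\ge0$. Let $\lambda_n$ be the spectral gap of the dynamics. Then $\tmix(1/4)=O(\log n)$ if and only if $\inf_n\lambda_n>0$. In that case, for every fixed $0<\epsilon<1$,
\[ \tmix(\epsilon)=\frac{\log n}{2\lambda_n}+O(1).\]
\end{maintheorem}

The main step does not use transitivity. Let $J$ be a symmetric nonnegative matrix with zero diagonal, indexed by a finite set $V$, and let $h\in\mathbb R^V$. The Ising measure on $\{\pm1\}^V$ is
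\[ \mu(x)\propto\exp\Big(\sum_{\{u,v\}}J_{uv}x_ux_v+\sum_vh_vx_v\Big).\]
Let $\sigma_v$ be the spin at $v$, let $\langle\cdot\rangle_0$ denote expectation with the same $J$ and no field, and put
\[ K=1\vee\max_v\Big(|h_v|+\sum_uJ_{uv}\Big),\qquad \chi=\max_v\sum_u\langle\sigma_u\sigma_v\rangle_0 .\]
We call the model \emph{transitive} if the permutations preserving $J$ and $h$ act transitively on $V$.

\begin{maintheorem}\label{T2}
There is a constant $C$, depending only on upper bounds for $K$ and $\chi$, such that the spectral gap satisfies $\lambda\ge1/C$ and the following hold.
\begin{enumerate}
\item For every $x$ and every $0<\epsilon<\frac12$,
\[ t_x(\epsilon)-t_x(1-\epsilon)\le C\log(1/\epsilon),\qquad \tmix(\epsilon)\ge\tfrac12\log n-C.\]
\item If the model is transitive, then for all $t\ge0$, with $y=\sqrt n\,e^{-\lambda t}$,
\[ \frac{y^2}{C+y^2}\le\sd(t)\le Cy .\]
\end{enumerate}
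\end{maintheorem}

Part (2) also shows that the window cannot be $o(1)$. On a graph of maximum degree $\Delta$, Fisher's self-avoiding walk bound~\cite{Fisher} gives $\chi\le1+\sum_{k\ge1}\Delta(\Delta-1)^{k-1}\tanh^k\beta$. Part (1) therefore yields the following.

\begin{maincoro}\label{C3}
Fix $\Delta$ and $\beta\ge0$ with $(\Delta-1)\tanh\beta<1$. On any sequence of graphs with maximum degree $\Delta$ and $n\to\infty$, with any uniformly bounded external fields, the dynamics has cutoff with a window of $O(1)$.
\end{maincoro}

On the lattice we can also treat low temperatures in the presence of a field, where $\chi$ is unbounded. Let $\fm_\infty(t)$ be half the difference between the expected spins at the origin of $\Z^d$ at time $t$ from the all-plus and all-minus states. It decays exponentially under strong spatial mixing, and more generally under weak spatial mixing \cite[Theorem~3.1]{MO}.

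\begin{maintheorem}\label{T4}
Fix $d\ge1$, $\beta\ge0$ and a constant field $h$ for which $\fm_\infty(t)$ decays exponentially. Then on $(\Z/\ell\Z)^d$ the mixing window is $O(1)$ from every initial state, the gap satisfies $|\lambda_\ell-\lambda_\infty|=O(1/\ell)$, and for fixed $0<\epsilon<1$,
\[ \tmix(\epsilon)=\frac d{2\lambda_\infty}\log\ell+O(1).\]
\end{maintheorem}

\subsection{Background and previous work}
The conjecture was proved for the complete graph in~\cite{LLP}. The method of~\cite{LS13}, which also gave $|\lambda_\ell-\lambda_\infty|\le\ell^{-1/2+o(1)}$, was extended in~\cite{LS14} to bounded-degree graphs of subexponential growth. Using information percolation, Lubetzky and Sly then obtained a window of $O(1)$ in two settings: on the torus at zero field for all $\beta<\beta_c$~\cite{LS16}, and on arbitrary graphs when $\beta\Delta$ is below a small absolute constant~\cite{LS17}. Yang and Sly~\cite{YS} recently obtained such a window for the Potts model on the torus at sufficiently high temperature.

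Pedrotti and Salez~\cite{PS} showed that a Poincar\'e inequality for the laws of the chain at all times bounds the window. This applies under positive Bakry--\'Emery curvature, and thus to the Ising model on bounded-degree graphs at high enough temperature. They proposed going further through a gradient bound of the form $\Gamma(P_tf)\le Ce^{-ct}P_t\Gamma f$ with $C>1$. Theorem~\ref{thm:grad} below is a bound of this form.

In the range of Corollary~\ref{C3}, mixing in time $O(\log n)$ is due to Mossel and Sly~\cite{MS}, and the range is sharp for that property. To our knowledge, cutoff on graphs of exponential growth was known only at high enough temperature. Our static inputs are the correlation inequality of Ding, Song and Sun~\cite{DSS} and the log-Sobolev inequality of Bauerschmidt and Dagallier~\cite{BD}. Unlike~\cite{LS13}, we treat only ferromagnets and heat-bath rates.

\subsection{Main techniques}
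The proof is organized around one property: after a bounded time, a single disagreement has fewer than one descendant on average, whatever the initial configuration. With polynomial growth this follows from the decay of the magnetization. With exponential growth it does not, because a disagreement might keep finding rare regions that are out of equilibrium. In Sections~\ref{sec:eq} and~\ref{sec:contr} we show that such regions are superexponentially rare. We trap the chain between two stationary chains, whose distance is a nonnegative function of the noise with a small Hessian. As in Glaeser's inequality $|g'|^2\le2g\sup|g''|$ for $g\ge0$~\cite{Glaeser}, such a function has a small gradient where it is small, and this makes it concentrated.

In Section~\ref{sec:window} we turn this $\ell^1$ contraction into an $\ell^2$ gradient bound, by an integration by parts on Poisson space that only sees the surviving perturbations. The idea is related to the revealment inequality of Schramm and Steif~\cite{SS}. Section~\ref{sec:loc} identifies the exact rate. Section~\ref{sec:conv} shows that logarithmic mixing forces $K$ and $\chi$ to be bounded.

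\section{Preliminaries}\label{sec:prelim}

Constants $c,C>0$ may change from line to line, and subscripts indicate additional dependence. In this section they depend only on $K$. We write $|\cdot|$ for the Euclidean norm and $\|\cdot\|_p$ for the norm of $L^p(\mu)$ or of a random variable.

\subsection{Glauber dynamics}
Let $x^v$ be $x$ with the spin at $v$ flipped, and put
\[ S_vf(x)=f(x^v),\qquad D_vf=\tfrac12\sigma_v(f-S_vf),\qquad M=\sum_v\sigma_v .\]
With $b_v=\tanh(h_v+\sum_uJ_{uv}\sigma_u)$, the generator is $L=\sum_v(b_v-\sigma_v)D_v$. Its flip rates $c_v=\frac12(1-\sigma_vb_v)$ lie in $[\kappa,1-\kappa]$, where $\kappa=\frac12e^{-2K}$. The semigroup $P_t$ preserves increasing functions. The carr\'e du champ and the Dirichlet form are
\[ \Gamma f=2\sum_vc_v(D_vf)^2,\qquad \cE(f,g)=\sum_v\mu\big((1-b_v^2)D_vf\,D_vg\big),\]
and $\cE(f)=\cE(f,f)$. Testing with $\sigma_v$ gives $\lambda\le1$. We write
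\begin{equation}\label{eq:var}
\sV_tf=P_tf^2-(P_tf)^2=2\int_0^tP_{t-s}\Gamma(P_sf)\,ds .
\end{equation}
Conditioning on the spins off $v$ and using the FKG inequality gives
\begin{equation}\label{eq:fkg}
\Cov_\mu(g,\sigma_v)\ge c\,\mu(D_vg)\qquad\text{for increasing }g.
\end{equation}
If a function has variance at most $w$ under both $\nu$ and $\nu'$, and its two means differ by $\delta$, then \cite[\S7.3]{LPW}
\begin{equation}\label{eq:tv}
\|\nu-\nu'\|_{\textsc{tv}}\ge\delta^2/(\delta^2+4w).
\end{equation}

For a nonnegative array $a(v_1,\dots,v_k)$, let $\|a\|$ be the largest sum obtained by fixing one index and summing over the others. If two arrays are multiplied along one shared index, summed or not, the product has norm at most the product of the norms. For a matrix, $\|a\|$ bounds the $\ell^2$ operator norm. Our basic quantities are
\begin{align*}
A^p_t(v,u)&=\|D_vP_t\sigma_u\|_p,&\fa_p(t)&=\|A_t^p\|,\\
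H^p_t(v,w,u)&=\|D_wD_vP_t\sigma_u\|_p,&\fh_p(t)&=\|H^p_t\|.
\end{align*}
We omit $p$ when $p=\infty$. Under any monotone coupling of the chains from $x$ and $x^v$, the probability of a disagreement at $u$ at time $t$ is $D_vP_t\sigma_u(x)$.

\subsection{The gradient semigroup}
Put $B_{vu}=D_vb_u\in[0,\tanh J_{uv}]$. For a vector of functions $\xi=(\xi_v)$ define
\[ (\cV\xi)_v=-\xi_v+\sum_uB_{vu}S_v\xi_u,\qquad Q_t=e^{t(L+\cV)} .\]
The product rule $D_v(fg)=fD_vg+(D_vf)S_vg$ gives $DL=(L+\cV)D$, so
\[ DP_t=Q_tD .\]
This is a discrete form of the Helffer--Sj\"ostrand representation~\cite{HS}. The entries $Q_t(v,u)$ are positive operators, and $Q_t(v,u)1=D_vP_t\sigma_u$. In particular $\fa$ is submultiplicative. Duhamel's formula gives
\begin{multline}\label{eq:dyson}
Q_t(v,u)=e^{-t}\sum_{k\ge0}\ \sum_{v=v_0,\dots,v_k=u}\ \int_{t_0+\dots+t_k=t}\\
P_{t_0}B_{v_0v_1}S_{v_0}P_{t_1}\cdots B_{v_{k-1}v_k}S_{v_{k-1}}P_{t_k}.
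\end{multline}
Hence $A_t\le e^{tJ}$ entrywise, and $\fa(t)\le e^{K't}$ where $K'=\max_v\sum_u\tanh J_{uv}\le K$. Since $S_v$ has norm at most $e^{2K}$ on every $L^p(\mu)$, the operator $Q_t(v,u)$ has norm at most $\bar A_t(v,u)$ there, where $\bar A_t=\exp(te^{2K}J)$.

\begin{lemma}\label{lem:holder}
Let $R=\sum_{k\ge0}(J/2K)^k$, so that $\|R\|\le2$. Then
\[ |Q_t(v,u)f|\le e^{Ct}R(v,u)\big(P_t|f|^{3/2}\big)^{2/3}.\]
\end{lemma}
\begin{proof}
Fix $v_0,\dots,v_k$. Let $N_j$ count the increasing $j$-tuples of times at which the chain flips $v_0,\dots,v_{j-1}$ respectively, with $N_0=1$. The corresponding integral in \eqref{eq:dyson} is at most $\kappa^{-k}\prod_iJ_{v_iv_{i+1}}\E[|f(X_t)|N_k]$. Put $z=2K/\kappa$ and $W=\sum_{j\le k}z^jN_j$. A flip at $y$ multiplies $W$ by $1+zw_y$, where $w_y\ge0$ and $\sum_yw_y\le1$. By convexity, $\E W^3\le e^{(1+z)^3t}$. Thus $\|N_k\|_3\le z^{-k}e^{Ct}$, and H\"older's inequality concludes the proof.
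\end{proof}

\subsection{Second derivatives}
Let $Q^{(2)}_t=e^{t(L+\cV_1+\cV_2)}$ act on arrays of functions $\zeta_{vw}$, where $\cV_i$ is $\cV$ acting on the $i$-th index. It has an expansion like \eqref{eq:dyson}, so its entries obey the tensor squares of the norm bounds stated after \eqref{eq:dyson}. Differentiating once more, $\xi=DP_tf$ and $\zeta_{vw}=D_w\xi_v$ satisfy
\begin{equation}\label{eq:hess}
\partial_t\zeta_{vw}=\big((L+\cV_1+\cV_2)\zeta\big)_{vw}+\sum_u\big[(D_wB_{vu})S_wS_v\xi_u-2\one_{v=w}B_{vu}D_v\xi_u\big].
\end{equation}
The coefficients of the last sum are bounded by $J_{uv}J_{uw}+2\one_{v=w}J_{uv}$, an array of norm at most $3K^2$. Hence $\fh(t)\le3K^2te^{2K't}$. Call $f$ \emph{$\Lambda$-smooth} if $\|D_vf\|_\infty\le\Lambda$ and $\sum_w\|D_wD_vf\|_\infty\le\Lambda$ for all $v$. The same equation shows that
\begin{equation}\label{eq:smooth}
f\text{ is $\Lambda$-smooth}\ \Longrightarrow\ P_tf\text{ is $(1+3K^2t)e^{2K't}\Lambda$-smooth}.
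\end{equation}

\begin{lemma}\label{lem:two}
For each $T$ there is an array $\Xi_T$ with $\|\Xi_T\|\le C_T$ such that
\begin{equation}\label{eq:factor}
Q^{(2)}_T(vw,v'w')1\le(D_vP_T\sigma_{v'})(D_wP_T\sigma_{w'})+\Xi_T(v,w,v',w').
\end{equation}
If $\|Q^{(2)}_T(vw,v'w')\|_{p\to p}\le\sum_iU_i(v,v')U_i(w,w')+C'\,\Xi_T(v,w,v',w')$ for some nonnegative matrices $U_i$, then
\begin{equation}\label{eq:hrec}
\fh_p(t+T)\le\sum_i\|U_i\|^2\,\fh_p(t)+C_T(1+C')\fa_p(t).
\end{equation}
In particular, $\fh(t+T)\le\fa(T)^2\fh(t)+C_T\fa(t)$.
\end{lemma}
\begin{proof}
Apply $\partial_t-L-\cV_1-\cV_2$ to $\zeta_{vw}=(D_vP_t\sigma_{v'})(D_wP_t\sigma_{w'})$. The result is bounded in absolute value by
\begin{multline*}
4\sum_yH_t(v,y,v')H_t(w,y,w')+2(JA_t)(v,v')H_t(v,w,w')\\+2(JA_t)(w,w')H_t(v,w,v').
\end{multline*}
This array has norm at most $C_T$ for $t\le T$, so Duhamel's formula gives \eqref{eq:factor}. Next solve \eqref{eq:hess} on $[t,t+T]$ with $f=\sigma_u$. The source term contributes at most $C_T\fa_p(t)$. In the term containing $\Xi_T$, use $H^p_t(v',w',u)\le CA_t^p(v',u)$. This gives \eqref{eq:hrec}.
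\end{proof}

\subsection{Two elementary estimates}
The next lemma compares a gradient with its average over a short time.

\begin{lemma}\label{lem:avg}
Let $\mathcal L$ generate a finite Markov chain with semigroup $\cP$ and carr\'e du champ $\Gamma$. Suppose that the vector-valued functions $\eta_s$ satisfy $\partial_s\eta=\mathcal L\eta+e$, where $|e|^2\le C(|\eta|^2+\Gamma\eta+E_s)$, $E_s\ge0$ and $\Gamma\eta=\sum_u\Gamma\eta_u$. For $r\le1$ put $U=\cP_r|\eta_0|^2+\int_0^r\cP_{r-s}E_s\,ds$. Then
\[ |\eta_r|^2\le CU,\qquad\Big|\eta_r-\frac1r\int_0^r\cP_{r-s}\eta_s\,ds\Big|^2\le CrU .\]
The same holds for time-dependent generators.
\end{lemma}
\begin{proof}
We have
\[ \tfrac d{ds}\cP_{r-s}|\eta_s|^2=\cP_{r-s}(2\eta\cdot e-2\Gamma\eta)\le\cP_{r-s}(C|\eta|^2+E_s-\Gamma\eta).\]
By Gronwall's inequality, $\sup_s\cP_{r-s}|\eta_s|^2$ and $\int_0^r\cP_{r-s}\Gamma\eta_s\,ds$ are at most $CU$. Now apply Cauchy--Schwarz to $\eta_r-\cP_{r-s}\eta_s=\int_s^r\cP_{r-s'}e_{s'}\,ds'$.
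\end{proof}

The lemma applies to $\eta_s=DP_sf$ with $E=0$, so $|DP_tf|^2\le Ce^{Ct}P_t|Df|^2$. We will also use the following fact, proved by induction. If $y\le C$ on $[0,T]$ and $\theta\in(0,1)$, then
\begin{equation}\label{eq:rec}
y(t+T)\le Ce^{-\theta\rho t}y(t)^{1-\theta}\text{ for all }t\ \Longrightarrow\ y(t)\le C'e^{-\rho t},
\end{equation}
with $C'$ uniform over $0\le\rho\le1$.

\section{Estimates in equilibrium}\label{sec:eq}

In this section and the next, constants depend on $K$ and $\chi$. We write $\mu^{h'}$ for the measure with field $h'$, and use two known results.
\begin{itemize}
\item For every field $h'$, $\Cov_{\mu^{h'}}(\sigma_u,\sigma_v)\le\langle\sigma_u\sigma_v\rangle_0$ \cite[Corollary~1.3]{DSS}. By Griffiths' inequality, $\Cov(\sigma_v,M)\le\chi$ for all fields and all smaller couplings.
\item The log-Sobolev constant is bounded below in terms of $K$ and $\chi$ \cite[Theorem~1.1]{BD}. Hence $\|P_t\|_{p\to q}\le1$ whenever $q-1\le(p-1)e^{ct}$~\cite{DS}.
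\end{itemize}
Applying hypercontractivity to each factor of \eqref{eq:dyson} gives $\|Q_t(v,u)\|_{p\to q}\le\bar A_t(v,u)$ for these $p,q$, and likewise for $Q^{(2)}_t$.

\begin{lemma}\label{lem:russo}
For every field and every increasing $g$, $\Cov(g,M)\le e^{2K\chi}\sum_v\mu(D_vg)$.
\end{lemma}
\begin{proof}
We use the interpolation of~\cite{BD} in the form of stochastic localization~\cite{CE}, driven by the positive semidefinite matrix $\hat J=J+KI$. This is a martingale $(\mu_t)_{0\le t\le1}$ of Ising measures with couplings $(1-t)J$ and random fields, for which $d\mu_t(f)=\Cov_t(f,\sigma)^{\top}\hat J^{1/2}dW_t$. By It\^o's formula and FKG,
\[ \tfrac d{dt}\E\Cov_t(g,M)=-\E\big[\Cov_t(g,\sigma)^{\top}\hat J\Cov_t(\sigma,M)\big]\ge-2K\chi\,\E\Cov_t(g,M).\]
Finally, $\mu_1$ is a product measure, so $\Cov_1(g,M)\le\sum_v\mu_1(D_vg)$.
\end{proof}

\begin{lemma}\label{lem:sandwich}
For $t\ge1$ and all $x$, we have $\mu^{h-\epsilon_t}\preceq P_t(x,\cdot)\preceq\mu^{h+\epsilon_t}$ in the stochastic order, where $\epsilon_t=Ce^{-ct}$. Consequently $\|P_t\sigma_v-\mu(\sigma_v)\|_\infty\le Ce^{-ct}$.
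\end{lemma}
\begin{proof}
Independently for each site, with probability at least $c$, its last update in $[0,1]$ yields a minus regardless of the other spins. By Holley's criterion, $P_1(x,\cdot)\preceq\mu^{h+\epsilon_1}$ for a large constant $\epsilon_1$. Let $0\le\epsilon\le\epsilon_1$, and let $b^\epsilon_v$ correspond to the field $h+\epsilon$. For increasing $f$, stationarity and Lemma~\ref{lem:russo} give
\[ -\mu^{h+\epsilon}(Lf)=\sum_v\mu^{h+\epsilon}\big((b_v^\epsilon-b_v)D_vf\big)\ge c\,\epsilon\,\partial_\epsilon\mu^{h+\epsilon}(f).\]
So if $\epsilon_s=\epsilon_1e^{-c(s-1)}$ and $g$ is increasing, then $\mu^{h+\epsilon_s}(P_{t-s}g)$ is nondecreasing in $s\in[1,t]$. This proves the upper bound, and the lower bound is symmetric.
\end{proof}

\begin{lemma}\label{lem:eq}
For $1\le p<\infty$ and all $t$, $\fa_p(t)\le Cp^Ce^{-ct}$ and $\fh_p(t)\le C_p$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:russo}, $\frac d{dt}\Cov(M,P_t\sigma_u)=-\cE(M,P_t\sigma_u)\le-c\Cov(M,P_t\sigma_u)$. The symmetric matrix $\Cov(\sigma_v,P_t\sigma_u)$ therefore has norm at most $\chi e^{-ct}$, and \eqref{eq:fkg} gives $\fa_1(t)\le Ce^{-ct}$. For a constant $T$, hypercontractivity and H\"older's inequality give
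\[ \fa_4(t+T)\le C\fa_2(t)\le C\fa_1(t)^{1/3}\fa_4(t)^{2/3},\]
so $\fa_4(t)\le Ce^{-ct}$ by \eqref{eq:rec}. For $p\geq4$, hypercontractivity over a time $C\log p$ gives the bound on $\fa_p$, with $\fa\le e^{Kt}$ covering shorter times.

For $\fh_p$ we may assume that $p$ is large. Let $\mathcal K=Q^{(2)}_T(vw,v'w')$ and $\theta=2/p$, and put $y=\bar A_T(v,v')\bar A_T(w,w')$. Positivity gives $|\mathcal Kf|\le(\mathcal K1)^{1-\theta}(\mathcal K|f|^{p/2})^\theta$, and $\|\mathcal K\|_{2\to4}\le y$ for large $T$. Hence, for every $0<\delta<1$,
\[ \|\mathcal K\|_{p\to p}\le\|\mathcal K1\|_{2p}^{1-\theta}y^\theta\le\delta y+\delta^{-4/p}\big(A^{4p}_T(v,v')A_T^{4p}(w,w')+\Xi_T\big),\]
using \eqref{eq:factor}. Take $\delta=\frac14\|\bar A_T\|^{-2}$. Then $\delta^{-4/p}\fa_{4p}(T)^2\le C_pe^{(C/p-2c)T}$, which is at most $\frac14$ for a large $T=T(p)$. Now \eqref{eq:hrec} gives $\fh_p(t+T)\le\frac12\fh_p(t)+C_p$.
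\end{proof}

\section{Contraction from every configuration}\label{sec:contr}

The goal of this section is the following.

\begin{theorem}\label{thm:contr}
There is $T_*=T_*(K,\chi)$ such that $\fa(T_*)\le\frac12$.
\end{theorem}

\subsection{Two ordered stationary chains}
Let $N\ge2$. Let $h^-\le h^+$ be fields within $1$ of $h$, with $h^+-h^-\le2/N$. The results of Section~\ref{sec:eq} apply to them, with $K+1$ in place of $K$. Superscripts $\pm$ refer to these fields. Take \emph{any} coupling $Y^-_0\le Y_0^+$ of $\mu^-$ and $\mu^+$, and run the two chains with the same clocks and the same uniform update variables. Call $a\in[0,1]^V$ \emph{admissible} if $\sum_wa_w\le N$, and put
\[ Z_t(a)=\sum_wa_w\big(Y^+_t(w)-Y_t^-(w)\big).\]
We write $U\prec N^\theta$ if $\|U\|_p\le C_{p,\gamma}N^{\theta+\gamma}$ for all $p<\infty$ and $\gamma>0$, uniformly in the times, the weights and the coupling.

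\begin{proposition}\label{prop:pair}
There is $C_1$ such that for each $k\ge0$ we have $Z_t(a)\prec N^{2^{-k}}$ for all admissible $a$ and all $t\ge kC_1\log N$.
\end{proposition}
\begin{proof}
The case $k=0$ is trivial. Put $s_0=C_1\log N$. We assume that $Z_{t'}(a')\prec N^\theta$ for all admissible $a'$ and all $t'\ge t-s_0$, and prove $Z_t(a)\prec N^{\theta/2}$.

Let $\cP$ and $\mathcal L$ be the semigroup and generator of the pair $Y=(Y^-,Y^+)$. For a state $y=(x,x')$ with $x\le x'$, define
\begin{gather*}
F^\pm_s=P_s^\pm\Big(\sum_wa_w\sigma_w\Big),\qquad \xi_s^\pm=DF_s^\pm,\\
G_s(y)=F_s^+(x')-F_s^-(x),\qquad \eta_s(y)=\xi_s^+(x')-\xi_s^-(x).
\end{gather*}
Below, a function with index $s\le s_0$ is evaluated at $Y_{t-s}$ when it is treated as a random variable. As $s$ decreases, $G_s$ is a nonnegative martingale ending at $Z_t(a)$. By Lemma~\ref{lem:sandwich}, $G_{s_0}\le C$ if $C_1$ is large. By Lemma~\ref{lem:eq},
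\begin{equation}\label{eq:abar}
\max_u\|\xi^\pm_{s,u}\|_p\le C_p,\qquad\sum_u\|\xi^\pm_{s,u}\|_p\le C_pN .
\end{equation}
Any family of variables satisfying such bounds for all $p$ has maximum $\prec1$, since the $p$-th moment of the maximum is at most $C_pN$.

\smallskip\noindent\emph{Step 1: terms located near a disagreement.}
Let $\mathcal D=\{w:x_w\ne x'_w\}$ and $\delta_w=\one_{w\in\mathcal D}+\sum_{u\in\mathcal D}J_{uw}+1/N$. Define
\[ E_s=\sum_{u,v}(J_{uv}+\one_{u=v})(\delta_u+\delta_v)\big[(S_v\xi^+_{s,u}(x'))^2+(S_v\xi_{s,u}^-(x))^2\big].\]
A site $w$ flips in only one of the chains at rate at most $C\delta_w$. It flips in both only if $w\notin\mathcal D$, and then at a rate in $[c,1]$. So, with $\Gamma$ the carr\'e du champ of the pair,
\begin{equation}\label{eq:GammaG}
\Gamma G_s\le C(|\eta_s|^2+E_s).
\end{equation}
We have $\partial_s\eta=\mathcal L\eta+e$, where $e=(\cV^+\xi^+)(x')-(\cV^-\xi^-)(x)$. For $v\notin\mathcal D$, writing $y^v=(x^v,x'^v)$,
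\[ e_v=-\eta_v+\sum_uB^+_{vu}(x')\eta_u(y^v)+\sum_u\big(B^+_{vu}(x')-B^-_{vu}(x)\big)S_v\xi^-_u(x),\]
and $|B^+_{vu}(x')-B^-_{vu}(x)|\le2J_{uv}\delta_u$. For $v\in\mathcal D$ we have $\delta_v\geq1$, and we bound the two sums over $u$ in $e_v$ separately. Cauchy--Schwarz gives $|e|^2\le C(|\eta|^2+\Gamma\eta+E_s)$, so Lemma~\ref{lem:avg} applies.

We claim that $E_s\prec N^\theta$. Fix $p$ and $\gamma$, let $q$ be large, and put $\bar a_u=\max_\pm\|\xi_{s,u}^\pm\|_{q}$. By \eqref{eq:abar}, the terms with $|S_v\xi^\pm_u|\le N^\gamma\bar a_u$ contribute at most $C_qN^{2\gamma}(Z_{t-s}(a')+1)$ for a deterministic admissible $a'$. The other terms have total $L^p$ norm at most $C\sum_u\bar a_u^2N^{-\gamma(q/p-2)}$, which is bounded for large $q$. This proves the claim.

\smallskip\noindent\emph{Step 2: positivity bounds the averaged gradient.}
Let $r\le1$ be a small constant. For $s\ge r$ put $\bar\eta_s=\frac1r\int_0^r\cP_{r_1}\eta_{s-r_1}dr_1$. We claim that for each constant $\Upsilon\ge1$,
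\begin{equation}\label{eq:glaeser}
|\bar\eta_s|\le\frac{G_s}{r\Upsilon}+U_s,\qquad\text{where }U_s\prec1\text{ with constants depending on }\Upsilon.
\end{equation}
Fix $y$ and a vector $\vartheta$ with $|\vartheta|\le\Upsilon$, all of whose entries are at most a small constant $c_0$ in absolute value. Then $L^\pm+\vartheta\cdot D$ generates an attractive spin system, with semigroup $P^{\pm,\vartheta}$, and monotonicity gives
\begin{equation}\label{eq:pos}
P_r^{+,\vartheta}F^+_{s-r}(x')\ge P_r^{-,\vartheta}F^-_{s-r}(x).
\end{equation}
Omitting the signs, two applications of Duhamel's formula give
\[ P_r^\vartheta F_{s-r}=F_s+\int_0^rP_{r_1}(\vartheta\cdot\xi_{s-r_1})\,dr_1+\int_0^r\!\!\int_0^{r_1}\sum_{v,w}\vartheta_v\vartheta_wP^\vartheta_{r_2}W_{vw}\,dr_2\,dr_1,\]
where $W_{vw}=D_vP_{r_1-r_2}D_wF_{s-r_1}$. By Girsanov's formula and Cauchy--Schwarz, $|P^\vartheta_{r_2}W_{vw}|\le e^{C\Upsilon^2}(P_{r_2}W_{vw}^2)^{1/2}$. The matrix on the right does not depend on $\vartheta$. Since $\fh_p\le C_p$ and $Y^\pm$ are stationary, its row sums and its column sums satisfy bounds like \eqref{eq:abar}. Its operator norm is therefore $\prec1$. Thus \eqref{eq:pos} yields
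\[ 0\le G_s+r\,\vartheta\cdot\bar\eta_s+U_s'\]
simultaneously for all such $\vartheta$, with $U'_s\prec1$. If $\vartheta=-\Upsilon\bar\eta_s/|\bar\eta_s|$ is allowed, this is \eqref{eq:glaeser}. If it is not, then $|\bar\eta_s|\le\Upsilon c_0^{-1}\max_u|\bar\eta_{s,u}|\prec1$.

\smallskip\noindent\emph{Step 3: concentration.}
Fix $\gamma\le\frac12$ and $p\ge1/\gamma$. Let $g(s)$ and $\phi(s)$ be the $L^p$ norms of $G_s$ and $|\eta_s|$. Let $\mathrm{err}$ denote a quantity at most $C_{p,\gamma,\Upsilon}N^{\theta/2+\gamma}$. Since $\eta_0=0$, Lemma~\ref{lem:avg} gives $\phi(s)\le\mathrm{err}$ for $s\le r$. If $r$ is a small enough constant, the lemma and \eqref{eq:glaeser} give
\[ \phi(s)\le\tfrac12\phi(s-r)+\frac{g(s)}{r\Upsilon}+\mathrm{err}\qquad(r\le s\le s_0).\]
With $\sM=\sup_{s\le s_0}e^{\gamma s}g(s)$, it follows that $\phi(s)\le C\Upsilon^{-1}\sM e^{-\gamma s}+\mathrm{err}$.

Now apply the Burkholder--Rosenthal inequality to $G$. By \eqref{eq:abar}, the expected sum of the $p$-th powers of its jumps is at most $C_ps_0N$. Together with \eqref{eq:GammaG}, this gives
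\[ g(s)\le C_p\Big(\int_s^{s_0}\phi^2\Big)^{1/2}+s_0\,\mathrm{err}\le\frac{C_p}{\Upsilon\sqrt\gamma}\,\sM e^{-\gamma s}+s_0\,\mathrm{err}.\]
Choose $\Upsilon=2C_p/\sqrt\gamma$. Then $g(0)\le\sM\le s_0e^{\gamma s_0}\,\mathrm{err}\le C_{p,\gamma}N^{\theta/2+C\gamma}$. Since $\gamma$ can be arbitrarily small, $Z_t(a)\prec N^{\theta/2}$.
\end{proof}

\subsection{Local equilibrium}
Put $[f]=\sum_w\|D_wf\|_\infty$. In the next statement it is essential that $C_\gamma$ does not depend on $p$.

\begin{proposition}\label{prop:local}
For $0<\gamma<1$ there is $C_\gamma$ such that, for all $x,f,p$, all $N\ge2$ and all $t\ge C_\gamma\log N$,
\[ \P_x\Big(|f(X_t)|>e\|f\|_{N^\gamma}+[f]/N\Big)\le C_{p,\gamma}N^{-p}.\]
\end{proposition}
\begin{proof}
We may assume that $[f]=1$ and that $N$ is large. Choose $t_0=C\log N$ so that $\epsilon=\epsilon_{t_0}\le N^{-2}$ in Lemma~\ref{lem:sandwich}. By Strassen's theorem, we can couple $X_{t_0}$ with $Y^\pm\sim\mu^{h\pm\epsilon}$ and $Y^0\sim\mu$ so that $Y^-\le X_{t_0}\le Y^+$ and $Y^0\le Y^+$. Run all four chains with common updates. Wherever $X$ and $Y^0$ disagree, so does one of the ordered pairs $(Y^-,Y^+)$ and $(Y^0,Y^+)$.

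Apply Proposition~\ref{prop:pair} to both pairs, with $N^2$ in place of $N$, with $a_w=1\wedge N^2\|D_wf\|_\infty$, and with $2^{1-k}<\gamma/2$. Except with probability $C_{p,\gamma}N^{-p}$, the sites where $X_t\ne Y^0_t$ have total weight at most $N^{\gamma/2}$. Those with $a_w<1$ then change $f$ by at most $2N^{\gamma/2-2}\le1/N$. The others form a subset of size at most $N^{\gamma/2}$ of the set $\{w:a_w=1\}$, which has at most $N^2$ elements. By Markov's inequality and a union bound, the probability that flipping some such subset in $Y_t^0$ makes $|f|$ exceed $e\|f\|_{N^\gamma}$ is at most $(CN^2)^{N^{\gamma/2}}e^{-N^\gamma}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:contr}}
Let $s\ge1$, $N=e^{(2K+2)s}$ and $f_{wu}=D_wP_s\sigma_u$. Define
\[ \hat A(w,u)=e\|f_{wu}\|_{N^\gamma}+[f_{wu}]/N .\]
By Lemma~\ref{lem:eq}, $\|\hat A\|\le CN^{C\gamma}e^{-cs}+\fh(s)/N$. Fix $\gamma$ small enough that this is at most $Ce^{-cs/2}$. Let $t=C_\gamma\log N=\Lambda s$, where $\Lambda$ is now a constant. We have
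\[ D_vP_{t+s}\sigma_u=\sum_wQ_t(v,w)f_{wu},\qquad f_{wu}\le\hat A(w,u)+A_s(w,u)\one_{\{f_{wu}>\hat A(w,u)\}}.\]
Lemma~\ref{lem:holder} and Proposition~\ref{prop:local} give, entrywise,
\[ A_{t+s}\le A_t\hat A+C_pe^{Ct}N^{-2p/3}RA_s .\]
Taking $p$ large, we get $\fa((\Lambda+1)s)\le Ce^{-cs/2}\fa(\Lambda s)+Ce^{-s}$. For $s$ above a constant this is at most $\frac12\fa(\Lambda s)+\frac18$. A bounded number of iterations brings $\fa$ below $\frac12$. \qed

\section{The cutoff window}\label{sec:window}

In this section and the next we assume only that
\begin{equation}\label{eq:C}
\fa(T_*)\le\tfrac12\quad\text{for some }T_*,
\end{equation}
and constants depend on $K$ and $T_*$. Submultiplicativity gives $\fa(t)\le Ce^{-ct}$. Applying $DP_t=Q_tD$ to an eigenfunction gives $\fa(t)\ge e^{-\lambda t}$, so $\lambda\ge c$.

\begin{theorem}\label{thm:grad}
Under \eqref{eq:C}, for every $f$,
\begin{gather}
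|DP_tf|^2\le Ce^{-ct}\,\sV_tf\qquad(t\ge1),\label{eq:fisher}\\
\sV_tf\le CP_t|Df|^2,\qquad|DP_tf|^2\le Ce^{-ct}P_t|Df|^2\qquad(t\ge0).\label{eq:poinc}
\end{gather}
\end{theorem}

\subsection{Interaction of two perturbations}
We realize an update at $u$ by rejection sampling, so that it reads few spins even when the degree is large. Draw independent pairs $(\varsigma_i,\mathcal S_i)$. The spin $\varsigma_i$ equals $\pm1$ with probability proportional to $e^{\pm h_u}$, and $\mathcal S_i$ contains each $w$ independently with probability $1-e^{-2J_{uw}}$. Stop at the first empty $\mathcal S_i$. The new spin is $\varsigma_i$ for the first $i$ such that the configuration equals $\varsigma_i$ on $\mathcal S_i$. This is the heat-bath rule, and it is monotone.

The \emph{range} $\mathcal S^u$ of the update consists of $u$ and all the $\mathcal S_i$. The number of trials is geometric with mean at most $e^{2K}$, so
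\begin{equation}\label{eq:range}
\max_y\sum_u\E\big[\one_{y\in\mathcal S^u}|\mathcal S^u|^2\big]\le C .
\end{equation}
An update with $\mathcal S_1=\emptyset$ is \emph{oblivious}. At each site, the oblivious updates of either sign arrive at a rate $\rho_{u,\pm}\in[\kappa,1]$. The updates form a Poisson process $\omega$. We write $dz$ for its intensity measure, and $\nabla_zF=F(\omega+z)-F(\omega)$.

\begin{lemma}\label{lem:inter}
For $t\ge1$ and every initial state, with $z,z'$ ranging over oblivious updates in the time interval $[0,1]$,
\[ \P(\nabla_zX_t\ne0)+\int\P(\nabla_z\nabla_{z'}X_t\ne0)\,dz'\le Ce^{-ct}.\]
\end{lemma}
\begin{proof}
The first term is at most $\fa(t-s)$, where $s$ is the time of $z$. To treat the second, we also allow a perturbation to be a flip of one initial spin. For initial flips at $v\ne w$, let $\Pi_t(v,w)$ be the maximum over initial states of the probability that the second difference of $X_t$ is nonzero. Set $\Pi_t(v,v)=0$.

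Fix $T$. As in~\cite{LS16}, define the history $\mathcal H(u)$ by starting from $\{u\}$ at time $T$, going back to time $0$, and adding the range of every update at a site of the current set. Call $v$ and $w$ \emph{linked} if there are $v',w'$ with $v\in\mathcal H(v')$, $w\in\mathcal H(w')$ and $\mathcal H(v')\cap\mathcal H(w')\ne\emptyset$.

Starting from $\{v\}$, sweep through $[0,T]$ forward, backward, forward and backward, adding every range that meets the current set. The resulting set $\mathcal B(v)$ contains every $v'$ with $v\in\mathcal H(v')$, and every $w$ linked to $v$. An update found in an earlier sweep adds nothing new, and the unexplored updates are still Poisson. By \eqref{eq:range} and Gronwall's inequality, $\E|\mathcal B(v)|^2\le C_T$.

Consider two perturbations in $[0,T]$, at sites $v$ and $w$. Let $\mathcal C$ and $\mathcal C'$ be the sets of disagreements that they cause separately at time $T$. If $v$ and $w$ are linked, then given the past, the second difference at time $T+t$ is nonzero with probability at most $2\fa(t)|\mathcal B(v)|$. If they are not linked, then $\mathcal C$ and $\mathcal C'$ are disjoint, and the two perturbations together flip exactly $\mathcal C\cup\mathcal C'$. By telescoping, that conditional probability is then at most $\sum_{v'\in\mathcal C,w'\in\mathcal C'}\Pi_t(v',w')$.

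The event $\{v'\in\mathcal C,\ \mathcal H(v')=\Lambda\}$ depends only on the updates at sites of $\Lambda$. Summing over pairs of disjoint histories gives
\[ \P(v'\in\mathcal C,\ w'\in\mathcal C',\ v,w\text{ not linked})\le\P(v'\in\mathcal C)\,\P(w'\in\mathcal C').\]
So the second difference at time $T+t$ is nonzero with probability at most
\begin{equation}\label{eq:square}
\sum_{v',w'}\P(v'\in\mathcal C)\P(w'\in\mathcal C')\Pi_t(v',w')+2\fa(t)\,\E\big[|\mathcal B(v)|\one_{w\in\mathcal B(v)}\big].
\end{equation}
For initial flips this gives $\|\Pi_{T+t}\|\le\fa(T)^2\|\Pi_t\|+C_T\fa(t)$. Since $\Pi_0=0$, we get $\|\Pi_t\|\le Ce^{-ct}$. Finally, apply \eqref{eq:square} to $z$ and $z'$ with $T=1$, using $\P(v'\in\mathcal C)\le e^J(v,v')$, and sum over $w$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:grad}}
We use the following identities on Poisson space~\cite{Last}. For bounded $I_z(\omega)$, put $\delta(I)=\sum_{z\in\omega}I_z(\omega-z)-\int I_z(\omega)\,dz$. Then
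\[ \E[F\delta(I)]=\E\!\int I_z\nabla_zF\,dz,\qquad\E\,\delta(I)^2=\E\!\int I_z^2dz+\E\!\iint\nabla_{z'}I_z\,\nabla_zI_{z'}\,dz\,dz'.\]

Fix $x$, $t\ge1$, $r\le\frac12$ and a unit vector $\vartheta$, and let $F=f(X_t)-P_tf(x)$. Put $k(z)=\pm\vartheta_v/(2\rho_{v,\pm})$ if $z$ is an oblivious update of sign $\pm$ at $v$ in $[0,r]$, and $k(z)=0$ otherwise. Let $I_z=k(z)\one\{\nabla_zX_t\ne0\}$. The indicator equals $1$ whenever $\nabla_zF\ne0$, so
\[ \int_0^r\vartheta\cdot P_sDP_{t-s}f(x)\,ds=\E\!\int k(z)\nabla_zF\,dz=\E[F\delta(I)].\]
Also $\nabla_{z'}I_z=0$ unless $\nabla_z\nabla_{z'}X_t\ne0$. Lemma~\ref{lem:inter} and the bound $2|k(z)k(z')|\le k(z)^2+k(z')^2$ therefore give $\E\,\delta(I)^2\le Ce^{-ct}$. By Cauchy--Schwarz and Lemma~\ref{lem:avg},
\[ |DP_tf|^2\le Cr^{-2}e^{-ct}\,\sV_tf+Cr\,P_r|DP_{t-r}f|^2 .\]
Fix $r$ with $Cr\le\frac12$ and iterate, using $P_s\sV_{t-s}f\le\sV_tf$. The iteration stops at a time $t'\in[\frac12,1]$. There $|DP_{t'}f|^2\le C\sV_{t'}f$, by \eqref{eq:var} and the bound $|DP_{t'}f|^2\le CP_{t'-s}|DP_sf|^2$. This proves \eqref{eq:fisher}.

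By \eqref{eq:var} and \eqref{eq:fisher}, for $T\ge1$,
\begin{equation}\label{eq:rho}
\sV_t(P_Tf)\le Ce^{-cT}\,\sV_{t+T}f .
\end{equation}
For $s\le T$, \eqref{eq:var} gives $\sV_sf\le C_TP_s|Df|^2$. Fix $T$ with $Ce^{-cT}\le\frac12$. Then
\[ \sV_{t+T}f=P_t\sV_Tf+\sV_t(P_Tf)\le CP_{t+T}|Df|^2+\tfrac12\sV_{t+T}f .\]
This is the first bound in \eqref{eq:poinc}. The second follows from it and \eqref{eq:fisher}. \qed

\subsection{Proof of Theorem~\ref{T2}, Part (1)}
By Theorem~\ref{thm:contr}, it suffices to argue under \eqref{eq:C}. The deduction is a version of the argument in~\cite{PS}. For a set $B$ and $s\ge1$, \eqref{eq:rho} shows that $P_s\one_B$ has variance at most $Ce^{-cs}$ under $P_t(x,\cdot)$, and hence also under $\mu$. If $\sd_x(t)\le1-\epsilon$, then \eqref{eq:tv} gives $|P_{t+s}(x,B)-\mu(B)|^2\le Ce^{-cs}/\epsilon$. This bounds the window.

Next, \eqref{eq:dyson} gives $D_vP_t\sigma_v\ge e^{-t}$, so the values of $P_tM$ at the all-plus and all-minus states differ by at least $2ne^{-t}$. Since $\sV_tM\le Cn$, \eqref{eq:tv} gives the lower bound on $\tmix$. \qed

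\section{The cutoff location}\label{sec:loc}

We continue to assume \eqref{eq:C}. We first show that the chain is hyperbounded out of equilibrium.

\subsection{Hyperboundedness along the dynamics}

\begin{lemma}\label{lem:log}
If $0\le\phi\le1$ is not identically zero, then $U=-\log P_2\phi$ satisfies $|D_vU|\le C$ for all $v$, and $|DU|^2\le CU$.
\end{lemma}
\begin{proof}
Condition the chain on $X_0=x$ and $X_1=y$. Let $N_u$ be the number of flips at $u$, and put $W_v=\sum_uJ_{uv}N_u$. A trajectory has weight $\exp(-\int\sum_uc_u)$ times the product of the rates of its flips. Fix the trajectory off $v$. As a function of the trajectory at $v$, including its initial spin, the weight is a constant times a factor between $\kappa^{N_v}e^{-C(1+W_v)}$ and $e^{C(1+W_v)}$.

This has two consequences. First, the conditional probability that $N_v\ge k$ is at most $e^{C(1+W_v)}/k!$. So $\E N_v\le C+\E W_v/(2K)$, and therefore $\max_v\E N_v\le C$. Second,
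\[ P_1(x^v,y)/P_1(x,y)\ge\E e^{-C(1+W_v)}\ge c\]
by Jensen's inequality. Thus $\phi_s=P_s\phi$ satisfies $c\le S_v\phi_s/\phi_s\le C$ for $s\ge1$, which gives the first claim.

For $s\in[1,2]$ put $\eta_s=D\phi_s/\phi_s$. Then $\partial_s\eta=\mathcal L_s\eta+\cV(\phi_s\eta)/\phi_s$, where $\mathcal L_s$ is the Doob transform with flip rates $c_vS_v\phi_s/\phi_s\in[c,C]$. Lemma~\ref{lem:avg} gives
\[ \phi_2|\eta_2|^2\le CP_{2-s}(\phi_s|\eta_s|^2)\le-C\tfrac d{ds}P_{2-s}(\phi_s\log\phi_s).\]
Integrating over $[1,2]$ and using $\phi_1\le1$ gives $|\eta_2|^2\le CU$. Finally, $|DU|\le C|\eta_2|$.
\end{proof}

\begin{lemma}\label{lem:hyper}
There are constants $T'$ and $a>4/3$ such that, for all $t$ and $\phi$,
\[ \big(P_t|P_{T'}\phi|^a\big)^{1/a}\le C\big(P_{t+T'}|\phi|^{4/3}\big)^{3/4}.\]
\end{lemma}
\begin{proof}
Suppose $\max_v|D_vg|\le\delta\le C$ and $|Dg|^2\le\delta^2b$ everywhere. By \eqref{eq:C} and \eqref{eq:poinc}, the martingale $P_{t-s}g(X_s)$ has jumps at most $C\delta$ and predictable variation at most $C\delta^2b$. Freedman's inequality gives, from any initial state and for any $t$,
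\begin{equation}\label{eq:freed}
\P\big(|g(X_t)-\E g(X_t)|\ge b/10\big)\le2e^{-cb/\delta}.
\end{equation}

Let $\nu=P_t(x,\cdot)$ and $T'=T+2$. Let $B$ be a set with $\nu P_{T'}(B)=e^{-b}$ and $b\ge4$. Put $f=\min(-\log P_2\one_B,\,b/2)$. By Lemma~\ref{lem:log}, \eqref{eq:freed} applies to $f$ with $\delta=C$, and hence to $P_Tf$ with $\delta=Ce^{-cT}$. Markov's inequality gives $\nu P_T(f<b/2)\le e^{-b/2}$, so $\nu(P_Tf)\ge0.4b$. For a large constant $T$ we get $\nu(P_Tf<0.3b)\le2e^{-2b}$. At any state where $P_Tf\ge0.3b$, \eqref{eq:freed} gives $P_{T'}\one_B\le P_Te^{-f}\le3e^{-cb}$. Therefore, for $1\le a\le2$,
\[ \nu\big((P_{T'}\one_B)^a\big)\le C\,\big(\nu P_{T'}(B)\big)^{1+c(a-1)}.\]
This bound is trivial when $b<4$. Choose $a>4/3$ with $(1+c(a-1))/a>3/4$. The lemma follows by writing $|\phi|=\int_0^\infty\one_{\{|\phi|>y\}}dy$ and using Minkowski's and Markov's inequalities.
\end{proof}

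Let $\tilde A_t(v,u)$ be the least constant such that $|Q_t(v,u)f|\le\tilde A_t(v,u)(P_tf^2)^{1/2}$ for all $f$. Put $\tilde\fa(t)=\|\tilde A_t\|$ and $q=3a/2>2$. By Lemmas~\ref{lem:holder} and~\ref{lem:hyper},
\[ \big(P_t|Q_{T'}(w,u)f|^q\big)^{1/q}\le CR(w,u)(P_{t+T'}f^2)^{1/2}.\]
By H\"older's inequality, $|Q_t(v,w)g|\le A_t(v,w)^{1-2/q}\tilde A_t(v,w)^{2/q}(P_t|g|^q)^{1/q}$. Composing these bounds gives $\tilde\fa(t+T')\le C\fa(t)^{1-2/q}\tilde\fa(t)^{2/q}$. By \eqref{eq:rec}, for $\rho\le1$,
\begin{equation}\label{eq:tilde}
\fa(t)\le Ce^{-\rho t}\text{ for all }t\ \Longrightarrow\ \tilde\fa(t)\le C'e^{-\rho t}\text{ for all }t.
\end{equation}

\subsection{The exact rate}
Suppose from now on that the model is transitive. Let $\fm(t)$ be half the difference between the values of $P_t\sigma_v$ at the all-plus and all-minus states.

\begin{lemma}\label{lem:rate}
Each of $\fa(t)$, $\tilde\fa(t)$, $\fa_1(t)$ and $\fm(t)$ lies between $ce^{-\lambda t}$ and $Ce^{-\lambda t}$.
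\end{lemma}
\begin{proof}
By transitivity,
\[ \fa_1(s)=\frac1n\sum_v\mu(D_vP_sM)\le C\big(\cE(P_sM)/n\big)^{1/2}\le Ce^{-\lambda s}.\]
For $f=D_wP_s\sigma_u\ge0$ we have $P_tf^2\le A_s(w,u)\big(\mu(f)+2\fa(t)[f]\big)$. Hence
\begin{equation}\label{eq:boot}
\fa(t+s)\le\tilde\fa(t)\sqrt{\fa(s)\big(\fa_1(s)+2\fa(t)\fh(s)\big)}.
\end{equation}
Suppose that $\fa(t)\le Ce^{-\rho t}$ with $c\le\rho\le\lambda$, and put $\rho'=\min(\lambda,5\rho/4)$. Let $\sM(s)=\sup_{s'\le s}e^{\rho's'}\fa(s')\geq 1$. Lemma~\ref{lem:two}, with $T$ chosen so that $\fa(T)^2\le\frac12e^{-\rho'T}$, gives $\fh(s)\le C\sM(s)e^{-\rho's}$. By \eqref{eq:tilde} and \eqref{eq:boot},
\[ e^{\rho'(t+s)}\fa(t+s)\le C_t\sqrt{\sM(s)}+Ce^{-\rho t/4}\sM(s).\]
Fixing $t$ with $Ce^{-\rho t/4}\le\frac12$ shows that $\sM$ is bounded by a constant. After a bounded number of such improvements, $\fa$, $\tilde\fa$ and $\fh$ are all at most $Ce^{-\lambda t}$. So is $\fm\le\fa$.

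Recall that $\tilde\fa(t)\ge\fa(t)\ge e^{-\lambda t}$. Multiplying \eqref{eq:boot} by $e^{\lambda t}$ and letting $t\to\infty$ gives $\fa_1(s)\ge ce^{-\lambda s}$. Finally, extend $f=P_tM$ multilinearly to $[-1,1]^V$, where it is still increasing. Comparing its values at $(1-\theta)x\pm\theta\one$ by Taylor's formula gives
\[ 2n\,\fm(t)\ge2\theta\sum_vD_vf(x)-C\theta^2n\,\fh(t).\]
Average over $x\sim\mu$ and take $\theta$ to be a small constant. This gives $\fm(t)\ge ce^{-\lambda t}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}, Part (2)]
For $|g|\le1$, Lemma~\ref{lem:rate} and \eqref{eq:fisher} give
\[ |DP_{t+1}g|\le\tilde\fa(t)\big(P_t|DP_1g|^2\big)^{1/2}\le Ce^{-\lambda t}.\]
The gradient of the multilinear extension obeys the same bound on $[-1,1]^V$, which has diameter $2\sqrt n$. Hence $\sd(t+1)\le C\sqrt n\,e^{-\lambda t}$, and the upper bound is trivial for times below $1$. For the lower bound, from one of the two extreme states the mean of $M$ differs from $\mu(M)$ by at least $n\fm(t)\ge cne^{-\lambda t}$. Apply \eqref{eq:tv} with $\sV_tM\le Cn$.
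\end{proof}

\subsection{Proof of Theorem~\ref{T4}}
Let $\fm_\ell$ denote $\fm$ on the torus. We have $A_t(v,u)\le\fm_\ell(t)$ and $A_t\le e^{tJ}$. In each row of $e^{tJ}$, the entries at distance more than $Ct$ sum to at most $e^{-2t}$. So $\fa(t)\le Ct^d\fm_\ell(t)+e^{-2t}$ for $t\ge1$. By finite speed of propagation, $\fm_\ell(t)\to\fm_\infty(t)$ for fixed $t$, and $|\fm_\ell(t)-\fm_\infty(t)|\le Ce^{-2t}$ for $t\le c\ell$. Thus \eqref{eq:C} holds with a fixed $T_*$ for all large $\ell$. Both parts of Theorem~\ref{T2} were derived from \eqref{eq:C} alone, so it remains to compare $\lambda_\ell$ with $\lambda_\infty$.

For $\ell'\ge\ell$ and $t=c\ell$, Lemma~\ref{lem:rate} shows that $e^{-\lambda_\ell t}$ and $e^{-\lambda_{\ell'}t}$ are both within constant factors of $\fm_\infty(t)$. Hence $\lambda_\ell$ converges to some $\hat\lambda$ at rate $O(1/\ell)$, and $\fm_\infty(t)\le Ce^{-\hat\lambda t}$. By monotonicity, every local function relaxes uniformly at rate $\hat\lambda$ in infinite volume, so $\lambda_\infty\ge\hat\lambda$.

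Conversely, for large $t$, the bound $\fa_1(t)\ge ce^{-\lambda_\ell t}$ and \eqref{eq:fkg} give a site $v$ within distance $Ct$ of the origin with $\Cov(\sigma_v,P_t\sigma_0)\ge ct^{-d}e^{-\lambda_\ell t}$. The Gibbs measure on $\Z^d$ is unique, so letting $\ell\to\infty$ gives $e^{-\lambda_\infty t}\ge ct^{-d}e^{-\hat\lambda t}$. Hence $\lambda_\infty=\hat\lambda$. \qed

\section{Logarithmic mixing bounds the susceptibility}\label{sec:conv}

In this section $h=0$ and the model is transitive. Since $K$ may now be unbounded, constants do not depend on it. Put $\mathsf e=\mu(1-b_v^2)=\cE(M)/n$.

Suppose $\sum_uJ_{uv}=K$, and let $f_v=\sum_uJ_{uv}\sigma_u$. The logarithm of the partition function is at least $nK/2$. It also equals $\frac n2\mu(\sigma_vf_v)$ plus the entropy of $\mu$. Hence $\mu(K-|f_v|)\le2\log2$, and Markov's inequality gives $\mathsf e\le C/K$. This bound is trivial when $K=1$. Testing the gap with $M$ and using Griffiths' inequality, we record
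\begin{equation}\label{eq:static}
\mathsf e\le C/K,\qquad\lambda\le\mathsf e/\chi,\qquad\chi\ge1+K' .
\end{equation}

\begin{theorem}\label{thm:conv}
If a sequence of such models with $n\to\infty$ satisfies $\tmix(1/4)\le A_0\log n$ for a constant $A_0\geq 1$, then $K$ and $\chi$ are bounded.
\end{theorem}
\begin{proof}
The mixing bound gives $\lambda\ge c/\log n$. By \eqref{eq:static}, $K\chi\le C\log n$ and $1+K'\le C\sqrt{\log n}$. The ratio $\rho=(1+K')\mathsf e/\chi$ is at most $\min(C/K,2K/\chi)$, so it suffices to bound it from below. Suppose that $\rho\to0$ along a subsequence. We will follow a slowly decaying statistic, after replacing $P_t$ by a combination of short-time operators.

\smallskip\noindent\emph{Polynomial approximation.}
Put
\[ \tau=\frac1{1+K'},\quad m=\Big\lceil\frac{A_0\log n}\tau\Big\rceil,\quad t=m\tau,\quad k=\Big\lfloor\frac{\log n}{100}\Big\rfloor,\quad\sL=e^{k^2/2m}.\]
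Then $\log\sL$ has order $\tau\log n\ge c\sqrt{\log n}$, and $\sL\le n^{1/200}$. Each of $\log n$, $1/\lambda$, $K$, $\chi$, $m$ and $e^{t\mathsf e/\chi}=e^{t\tau\rho}$ is therefore $\sL^{o(1)}$. By the spectral theorem and Jensen's inequality,
\begin{equation}\label{eq:slow}
\cE(M,P_tM)\ge\lambda\Cov(M,P_tM)\ge\lambda ne^{-t\mathsf e/\chi}=n\sL^{-o(1)}.
\end{equation}

Let $T_i$ be the Chebyshev polynomials and $(Z_j)$ simple random walk on $\Z$, so that $y^j=\E T_{|Z_j|}(y)$~\cite{Carne}. For $j\le m$ put $q_j(y)=\E[T_{|Z_j|}(y);|Z_j|\le k]$. On $[0,1]$ we have $|q_j|\le1$ and $|q_j(y)-y^j|\le2/\sL$. The coefficients of $q_j$ have absolute sum at most $3^k$. Define
\[ g=-LM,\qquad\Psi=q_m(P_\tau)M,\qquad\Phi_j=q_j(P_\tau)g,\qquad r_j=P_\tau\Phi_j-\Phi_{j+1}.\]
These functions have mean zero, $\Phi_0=g$ and $\Phi_m=-L\Psi$. Since $g$ is $2K^2$-smooth, \eqref{eq:smooth} shows that $\Psi$, $r_j$ and $P_s\Phi_j$ for $s\le\tau$ are $\Lambda$-smooth with $\Lambda=n^{1/25}$. The spectral theorem gives $\cE(P_s\Phi_j)\le n\sL^{o(1)}$ and $\cE(r_j)\le n\sL^{-2+o(1)}$.

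\smallskip\noindent\emph{Moment bounds.}
As in~\cite{AS}, the Poincar\'e inequality applied to $|f|^{q/2}$ gives $\|f\|_q^2\le\|f\|_{q/2}^2+\frac{q^2}{2\lambda}\|\Gamma f\|_{q/2}$. Iterating over powers of $2$ gives
\[ \|f-\mu(f)\|_q\le Cq\lambda^{-1/2}\|\Gamma f\|_q^{1/2}\qquad(q\ge2).\]
So for $q\le\sL$, a function with $\max_v\|D_vf\|_\infty\le CK\Lambda^2$ is within $n^{3/4}$ of its mean in $L^q(\mu)$. This applies to $\Gamma f$ when $f$ is $\Lambda$-smooth. Hence, for $2\le q\le\sL$,
\begin{equation}\label{eq:mom}
\|\Gamma(P_s\Phi_j)\|_q\le n\sL^{o(1)},\qquad\|r_j\|_q\le q\sqrt n\,\sL^{-1+o(1)}.
\end{equation}

\smallskip\noindent\emph{The initial state.}
Let $p=\sL^{1/2}$ and $\epsilon=\sqrt{p/(n\chi)}$, and let $\mu^\epsilon$ be the measure with constant field $\epsilon$. The function $\theta\mapsto\log\mu(e^{\theta M})$ is even and convex, with second derivative at most $n\chi$ by~\cite{DSS}. It follows that $\|d\mu^\epsilon/d\mu\|_{p/(p-1)}\le C$, so $\mu^\epsilon(|f|)\le C\|f\|_p$. By stationarity of $\mu^\epsilon$,
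\[ \mu^\epsilon(\Phi_m)=\sum_v\mu^\epsilon\big((b_v^\epsilon-b_v)D_v\Psi\big)=\epsilon\,\mu^\epsilon\Big(\sum_v(1-b_v^2)D_v\Psi\Big)+O(\epsilon^2n\Lambda).\]
The function in the last expectation has $\mu$-mean $\cE(M,\Psi)\ge\cE(M,P_tM)-2n/\sL$, and it is within $n^{3/4}$ of that mean in $L^p(\mu)$. By \eqref{eq:slow}, $\mu^\epsilon(\Phi_m)\ge\sqrt n\,\sL^{1/4-o(1)}$.

Since $|\Phi_m|\le2n\Lambda$, the event $\{\Phi_m\ge\sqrt n\,\sL^{1/5}\}$ has $\mu^\epsilon$-probability at least $1/n$. Start the zero-field chain from $\mu^\epsilon$ conditioned on this event. By H\"older's inequality, $\E|f(X_s)|\le C\|f\|_{p\log n}$ for all $f$ and $s$.

\smallskip\noindent\emph{Conclusion.}
With $t_j=t-j\tau$,
\[ g(X_t)-\Phi_m(X_0)=\sum_{j<m}\big[\Phi_j(X_{t_j})-P_\tau\Phi_j(X_{t_{j+1}})\big]+\sum_{j<m}r_j(X_{t_{j+1}}).\]
The first sum consists of martingale increments. By \eqref{eq:var} and \eqref{eq:mom}, its second moment is at most $n\sL^{o(1)}$. By \eqref{eq:mom}, the second sum has $L^1$ norm at most $\sqrt n\,\sL^{-1/2+o(1)}$. So $g(X_t)\ge\frac12\sqrt n\,\sL^{1/5}$ with probability tending to $1$. Under $\mu$, however, $g$ has mean zero and variance at most $\cE(g)/\lambda\le n\sL^{o(1)}$. Thus $\sd(t)\to1$, contradicting $t\ge\tmix(1/4)$.
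\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
Each of the two conditions implies that $K$ and $\chi$ are bounded: the first by Theorem~\ref{thm:conv}, and the second by \eqref{eq:static}. Theorem~\ref{T2} then gives both conditions and the formula for $\tmix(\epsilon)$.
\end{proof}

The conjecture in~\cite{LLP} is phrased for the discrete-time chain, assuming mixing in $O(n\log n)$ steps. That assumption gives mixing in time $O(\log n)$ in continuous time, so Theorem~\ref{T1} applies and $K$ is bounded. The discrete chain then holds with probability at least $\kappa$ at each step. For such lazy chains, cutoff in discrete time is equivalent to cutoff in continuous time~\cite{CS}. So the conjecture also holds in its original form.

\end{document}
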